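\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\p{\partial}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\begin{center}
{\Large\bf The Positive Mass Theorem:\\[3pt] Stability with Optimal Area Bounds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

The positive mass theorem singles out Euclidean space. Among the complete asymptotically flat manifolds of non-negative scalar curvature it is the only one without mass, and all others have positive mass. An effective form of the theorem should say how much of a space of mass $m$ is nearly Euclidean, and how large the remainder can be.

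Some remainder is unavoidable. A space of tiny mass may contain black holes, wells of arbitrary depth and volume, and thin strings along which distances collapse, cf.\ \cite{LS}, \cite{KX}. Huisken and Ilmanen proposed to cut off such parts and to measure the loss by the area of the cut, \cite[Sec.\ 9]{HI}. The Penrose inequality suggests the right size. In dimension three an outermost horizon has area at most $16\pi m^2$, and Ilmanen conjectured that this area suffices to cut off the whole remainder, see \cite[Conj.\ 1.2]{DS}.

\textbf{Classical and New Results}\quad The positive mass theorem goes back to Schoen and Yau \cite{SY1} in low dimensions and to Witten \cite{W} for spin manifolds. For the general case see Lohkamp \cite{Lo}, Schoen and Yau \cite{SY4}, and Brendle and Wang \cite{BW}.

Dong and Song \cite{DS} solved the stability problem of Huisken and Ilmanen in dimension three. Their cuts have area at most $m^2/\xi(m)$, for any prescribed positive continuous function with $\xi(m)\to0$ as $m\to0$, and they left Ilmanen's conjecture open. Wang and Zhang \cite{WZ} extended stability to all dimensions. For harmonic asymptotics they obtain a metric distortion $C\sqrt\ve$ outside a cut of area $C(m/\ve)^{(n-1)/(n-2)}$. In both results the area bound, measured in units of $m^{(n-1)/(n-2)}$, diverges as the approximation improves.

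We remove this loss in every dimension, and we prove Ilmanen's conjecture.

\subsection{Main Results of the Paper}

\textbf{Definition 1 (Asymptotically Flat Spaces)}\quad \emph{We consider smooth, connected, oriented, complete manifolds $(M^n,g)$, $n\ge3$, with finitely many ends. In each end, $g_{ij}-\delta_{ij}$ decays in the weighted $C^{2,\alpha}$-sense at some order $>\frac{n-2}2$, and $\scal(g)$ is integrable. One end is chosen, and $m$ is its ADM mass, normalized so that $(1+\frac m2|x|^{2-n})^{4/(n-2)}\delta$ has mass $m$.}

A \emph{region} is a closed connected domain $U\subset M$ with smooth compact boundary that contains a neighborhood of infinity in the chosen end. We write $d_U$ for its intrinsic length metric and $|\p U|$ for the area of its boundary.

\textbf{Definition 2 (Almost Euclidean Regions)}\quad \emph{A region $U$ is \textbf{$(\ve,D)$-Euclidean} if there is a Borel map $\Phi:U\to\R^n$ such that, for all $p,q\in U$ and all bounded Borel sets $S\subset\R^n$,}
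\begin{align}
\big|\,d_U(p,q)-|\Phi(p)-\Phi(q)|\,\big|&\le\ve\,|\Phi(p)-\Phi(q)|+D,\label{dis}\\
\big|\Vol(\Phi^{-1}(S))-\Vol(S)\big|&\le\ve\Vol(S)+D^n.\label{vol}
\end{align}

\textbf{Theorem 1 (Effective Positive Mass Theorem)}\quad \emph{For $n\ge3$ there is a constant $C_n$, and for each $\ve>0$ a constant $D=D(n,\ve)$, with the following property. Every asymptotically flat $(M^n,g)$ with $\scal(g)\ge0$ contains an $(\ve,D\,m^{1/(n-2)})$-Euclidean region $U$ with}
\[|\p U|\le C_n\, m^{\frac{n-1}{n-2}}.\]

The point is that $C_n$ does not depend on $\ve$. In dimension three we determine its best value.

\textbf{Theorem 2 (Sharp Area Bound)}\quad \emph{For $n=3$, Theorem 1 holds with} $|\p U|\le16\pi m^2$.

\textbf{Corollary (Ilmanen's Conjecture)}\quad \emph{Let $(M_i^n,g_i)$ be asymptotically flat with $\scal(g_i)\ge0$ and $m_i\to0$. Then there are regions $U_i\subset M_i$ with $|\p U_i|\le C_nm_i^{(n-1)/(n-2)}$, and with $|\p U_i|\le16\pi m_i^2$ if $n=3$, such that $(U_i,d_{U_i})$ converges to $\R^n$ in the pointed measured Gromov--Hausdorff topology, for any choice of base points.}

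To see this, let $\ve_i\to0$ so slowly that $D_i=D(n,\ve_i)\,m_i^{1/(n-2)}\to0$. By \eqref{vol}, the image of $\Phi_i$ meets every ball of radius $C_nD_i$. Hence, for any base points $p_i$, the maps $\Phi_i-\Phi_i(p_i)$ are the required approximations.

\textbf{Remark 1 (Sharpness)}\quad In the two-ended Schwarzschild space, a region containing both ends has twice the Euclidean volume growth, so it is not $(\ve,D)$-Euclidean for small $\ve$. Thus $\p U$ has to separate the ends, and $|\p U|\ge|S^{n-1}|(2m)^{(n-1)/(n-2)}$. Neither the exponent in Theorem 1 nor the constant in Theorem 2 can be improved.

\textbf{Remark 2 (Higher Dimensions)}\quad One expects the Schwarzschild constant to be admissible for $n\ge4$ as well, in line with the Penrose inequality in all dimensions \cite{BZ}. We do not prove this. Among other things, our argument uses harmonic coordinates to exclude short wormholes between distant places, and the relevant mass inequality is three-dimensional.

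\subsection{Classical and New Techniques}

\textbf{Coordinate Methods}\quad Dong and Song use the harmonic coordinates of Bray, Kazaras, Khuri and Stern \cite{BKKS}, and Wang and Zhang use minimal graphs. In both cases the mass bounds the Dirichlet energy of the distortion of the coordinates, and one removes the set where this distortion exceeds $\ve$. We take these energy estimates from them. They are our only use of the positive mass theorem in higher dimensions, which we do not reprove.

Removing all distorted points cannot give a uniform bound, since already the three-dimensional Schwarzschild metric is distorted up to a radius of order $m/\ve$. We therefore keep most of the distorted part near the finitely many places where the energy concentrates. Elsewhere its boundary has negligible area. This gives Theorem 1.

\textbf{Horizon Methods}\quad For Theorem 2 we also have to cut deep wells that contain no horizon. We use Gromov's $\mu$-bubbles \cite{G}, as Zhu \cite{Z} did for Penrose inequalities without horizon. A bubble is not minimal, so the Penrose inequality holds for it only up to an error. Near the Schwarzschild space no error is affordable, and every further cut has to be paid from the deficit in that inequality.

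To measure this deficit we use a discrete variant of Bray's conformal flow \cite{Br}, together with the doubling argument of \cite{BM} and \cite{Br}. Dong \cite{D} used these tools for the stability of the Penrose inequality. Two features of our version matter. The flow may inflate any part of the horizon, and this forces an almost extremal horizon to sit in one place. Also, all errors and all further cuts are \emph{superlinear} in the rate at which the flow uses up the deficit. Therefore they can be absorbed.

\subsection{The Scheme of Excision}

\textbf{Conventions}\quad Both theorems are scale invariant, and for $m=0$ they follow from the rigidity part of the positive mass theorem. So we assume that the given manifold has mass $1$. We fix $\ve\le10^{-4}$, and it suffices to find $(C_n\ve,D)$-Euclidean regions. Constants $C_n$ depend only on $n$. Constants $C,c>0$ may also depend on $\ve$, and on a parameter $\Lambda$ where one occurs.

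Auxiliary manifolds may have a compact boundary. The normal $\nu$ points to the chosen end, and the mean curvature $H$ is positive for large spheres in that end. A \emph{cut} is a set $Z$ of finite perimeter that contains $\p M$ and all other ends and avoids a neighborhood of infinity in the chosen end. Its area $|\p Z|$ includes the parts of $\p M$ that it leaves uncovered.

When an area bound is strict, we freely replace sets and Lipschitz functions by smooth approximations and round off corners. If a domain is a sublevel set of the intrinsic distance to a set $G$, smoothing might lengthen the way back to $G$. We repair this by adding thin tubes along the original paths to $G$ from the points of a finite net. Since $n\ge3$, such tubes have arbitrarily small area and volume.

For $n=3$, the part outside the outermost minimal surfaces completes to an \emph{exterior region}. It has one end, its boundary is minimal and possibly empty, and it contains no other closed minimal surface, \cite[Lemma 4.1]{HI}. The same applies if we start from a boundary with $H\le0$. We use the Penrose inequality in the following form, \cite{Br}, cf.\ \cite[Ch.\ 4]{Le}.

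\textbf{(P)}\quad \emph{If a one-ended asymptotically flat $3$-manifold of mass $m$ has $\scal\ge0$, and $H\le0$ on its boundary, then the least area of a cut is at most $16\pi m^2$. An exterior region whose boundary has area $16\pi m^2>0$ is the exterior Schwarzschild space.}

\textbf{Charts}\quad An \emph{$\ve$-chart of energy $\le t$} is a pair $(\beta,x)$ as follows. The function $\beta:M\to[0,1]$ is smooth, with $\int|\nabla\beta|^2\le t$. It vanishes near infinity in the chosen end, and it equals $1$ near $\p M$ and near infinity in the other ends. The map $x$ embeds $\{\beta<1\}$ into $\R^n$, is proper on the chosen end, and satisfies
\[(1+\ve)^{-1}|v|\le|dx(v)|\le(1+\ve)|v|.\]
We identify $\{\beta<1\}$ with its image and extend $\beta$ by $1$ to $\R^n$. The H\"older and Sobolev inequalities give, for compactly supported Lipschitz functions $\xi\ge0$ on $\R^n$,
\begin{equation}\label{sob}
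\int\big|\nabla\xi^{\frac{2n-2}{n-2}}\big|\le C_n\Big(\int|\nabla\xi|^2\Big)^{\frac{n-1}{n-2}}.
\end{equation}
By the coarea formula there is a regular value $s\in(\frac14,\frac12)$ for which $B_0=\{\beta\ge s\}$ has $|\p B_0|\le C_nt^{(n-1)/(n-2)}$. We call $B_0$ the \emph{bad set} of the chart.

\begin{proposition}[\textbf{Existence of Charts}]\label{charts}
Let $M$ have $\scal\ge0$ and mass $m>0$.

\emph{(i)} If $\p M=\emptyset$, there are a smooth map $u:M\to\R^n$, an $\ve$-chart $(\beta,u)$ of energy $\le Cm$, and a $1$-chart $(\beta',u)$ of energy $\le C_nm$.

\emph{(ii)} If $M^3$ is an exterior region, there is an $\ve$-chart $(\beta,u)$ of energy $\le Cm$, where $u:M\to\R^3$ is harmonic and $\p_\nu u=0$ on $\p M$.
\end{proposition}

By (ii), every $3$-manifold as in (P) with non-empty boundary has an $\ve$-chart of energy $\le Cm$. The next result turns any cut that leaves a bounded bad volume into an almost Euclidean region, at an arbitrarily small extra cost.

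\begin{proposition}[\textbf{Excision with a Margin}]\label{margin}
Let $u:M\to\R^n$ be smooth, and let $(\beta,u)$ be an $\ve$-chart of energy $\le\Lambda$ with bad set $B_0$. Let $Z_0$ be a smooth cut with $|\p Z_0|\le\Lambda$ and $\Vol(B_0\setminus Z_0)\le\Lambda$, such that
\begin{equation}\label{en}
\int_{(B_0\setminus Z_0)\cap\{|u^a-y|\le L\}}|\nabla u^a|^2\le\Lambda L\qquad\text{for }1\le a\le n,\ y\in\R,\ L\ge1.
\end{equation}
Then, for each $\eta>0$, there is a $(C_n\ve,D)$-Euclidean region with $|\p U|\le|\p Z_0|+\eta$, where $D=D(n,\ve,\Lambda,\eta)$.
\end{proposition}

\begin{corollary}
Theorem 1 holds.
\end{corollary}

\begin{proof}
Take the charts of \ref{charts}(i). Let $B_0$ and $Z_0$ be the bad sets of $\beta$ and $\beta'$, so that $|\p Z_0|\le C_n$. The second chart embeds $B_0\setminus Z_0$ as a bounded set of perimeter $\le C$. So its volume is at most $C$, and \eqref{en} follows because $du$ is bounded there. Now apply \ref{margin} with $\eta=1$.
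\end{proof}

For Theorem 2 it remains to treat the spaces that leave no margin.

\begin{proposition}[\textbf{Almost Extremal Spaces}]\label{extremal}
There are positive constants $h_0,V,D$, depending only on $\ve$, with the following property. Let $M^3$ be an exterior region of mass $1$ with $\scal\ge0$, and let $B_0$ be the bad set of the chart in \ref{charts}\emph{(ii)}. Assume that
\begin{equation}\label{hyp}
|\p Z|\ge(1-h_0)\,16\pi\qquad\text{for every cut $Z$ with }\Vol(B_0\setminus Z)\le V.
\end{equation}
Then $M$ contains a $(C_3\ve,D)$-Euclidean region with $|\p U|<16\pi$, or $M$ is the exterior Schwarzschild space.
\end{proposition}

\begin{corollary}
Theorem 2 holds.
\end{corollary}

\begin{proof}
We pass to the exterior region. Multiplying $\Delta u^a=0$ by the truncation of $u^a-y$ at $\pm L$ and integrating over $B_0$ bounds the left side of \eqref{en} by $2L|\p B_0|$. So, if \eqref{hyp} fails, \ref{margin} with $\eta=h_0$ gives a region with $|\p U|<16\pi$. Otherwise \ref{extremal} applies. A region with strict inequality can be pushed off the boundary, and it then lies in the original manifold. In the Schwarzschild case we take the whole exterior. A possible identification of horizon points in the original manifold changes distances only by a bounded amount.
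\end{proof}

The three propositions are proved as follows.
\begin{itemize}
\item Ch.\ \ref{s1}: We construct the charts and prove \ref{margin}.
\item Ch.\ \ref{s2}: We convert almost trapped boundaries into trapped ones.
\item Ch.\ \ref{s3}: We define the \emph{gain} of a horizon. If it is small, the exterior is almost Euclidean and the horizon lies in one ball, up to areas quadratic in the gain.
\item Ch.\ \ref{s4}: We construct a flow that bounds the total gain by the Penrose deficit.
\item Ch.\ \ref{s5} and \ref{s6}: We assemble the region and treat the borderline case.
\end{itemize}

\section{Excision with Prescribed Area}

\subsection{Charts and Intrinsic Distances}\label{s1}

\begin{proof}[Proof of \ref{charts}]
\textbf{1. The Defect.} We first obtain a map $u$, asymptotic to the coordinates of the chosen end, and a smooth function
\[F\ge\sum_{a,b}\big(\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}\big)^2\]
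that tends to $0$ in this end, exceeds $\frac12$ on $\p M$ and far out in the other ends, and satisfies
\begin{equation}\label{def}
\int_{\{F\le1/4\}}|\nabla F|^2\le C_nm.
\end{equation}
In case (ii), the asymptotically linear harmonic functions with Neumann condition satisfy $\int|\nabla^2u^a|^2/|\nabla u^a|\le16\pi m$, by \cite[Th.\ 1.2]{BKKS}. We let $F$ be the displayed sum. Then \eqref{def} follows at once, as in \cite[Lemma 3.1]{DS}.

In case (i) we recall the argument of \cite{WZ}. By the density theorem, \cite{SY2}, \cite{Le}, we may assume that the chosen end is harmonically flat. This changes the metric uniformly, and the mass, by arbitrarily little. By \cite[Th.\ 3.1, Lemma 3.3]{WZ} there are $\lambda_0=\lambda_0(n)>0$ and entire solutions $v_a$ of the minimal graph equation that decay on the other ends and satisfy, on the chosen end,
\[v_a=\lambda_0x^a+z_a+O_{3,\alpha}(r^{9/4-n}),\qquad|D^jz_a|\le C_{n,j}\,m\,r^{3-n-j}.\]
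Put $\theta_a=(1+|dv_a|^2)^{-1/2}$ and $g_a=\theta_a^{2/(n-1)}(g+dv_a^2)$. The Schoen--Yau identity \cite{SY3} gives, see \cite[Sec.\ 4]{WZ},
\[\scal(g_a)=\theta_a^{-\frac2{n-1}}\Big(\scal(g)+|\theta_a\nabla^2v_a|^2+\tfrac n{n-1}|d\log\theta_a|^2\Big),\]
with norms taken in the graph metric. After a linear change of coordinates, $g_a$ is asymptotically flat. Its mass is at most $C_nm$, since the first derivatives of its coefficients are bounded by $C_nmr^{1-n}+o(r^{1-n})$.

Let $\varphi_a$ minimize $\int\frac{4(n-1)}{n-2}|\nabla\varphi|^2+\scal(g_a)\varphi^2$, computed in $g_a$, among the functions tending to $1$ in the chosen end. Then $\varphi_a^{4/(n-2)}g_a$ is complete, asymptotically flat and scalar flat. Its mass is that of $g_a$ minus a dimensional multiple of the minimum. By the positive mass theorem, in the form recorded in \cite[Th.\ 2.1]{WZ}, the minimum is at most $C_nm$. We set $u^a=v_a/\lambda_0$, and we let $F$ be the displayed sum plus $\sum_a(\varphi_a-1)^2$. On $\{F\le\frac14\}$ all these metrics are comparable and $\varphi_a\ge\frac12$. This proves \eqref{def}.

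\textbf{2. Choice of a Sheet.} Let $\zeta\in[0,1]$ be a smooth function of $F$, equal to $1$ for $F\le\ve^2/8$ and to $0$ for $F\ge\ve^2/4$. On $\supp\zeta$, the map $u$ is a proper local diffeomorphism with the required distortion. For $y\in\R^n$ put
\[\Theta_1(y)=\max_{u(p)=y}\zeta(p),\qquad\Theta_2(y)=\Big(\sum_{u(p)=y}\zeta(p)^2\Big)^{1/2},\]
with value $0$ if there is no preimage. These functions are Lipschitz and equal $1$ near infinity. Their squared gradients are at most $C_n\sum_{u(p)=y}|\nabla\zeta|^2(p)$. Hence
\[\gamma=\min\{1,\,10(1+\Theta_2-2\Theta_1)\}\]
is non-negative, has compact support, and has energy $\le Cm$.

If $\gamma(y)<1$, then $\Theta_1(y)>0.9$ and $\Theta_2(y)<1.1$. So $y$ has exactly one preimage with $\zeta>0.9$. These preimages form a smooth section of $u$ over $\{\gamma<1\}$. We mollify $\min\{1,2\gamma\}$, transplant it to $M$ by this section, and extend it by $1$. This gives $\beta$. The same construction with $1$ in place of $\ve$ gives $\beta'$.
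\end{proof}

The following lemma plays the role of the Euclidean excision theorem in \cite[Sec.\ 4]{DS}.

\begin{lemma}[\textbf{Almost Straight Paths}]\label{paths}
Let $T\subset\R^n$ be a compact piecewise smooth domain with $|\p T|\le\Lambda$. Let $g\le25\,\delta$ be a metric on $E_0=\R^n\setminus T$, with $g\le(1+C_n\ve)\delta$ outside a bounded set $T'$ of volume $\le\Lambda$. Then there are $s_0\le C$ and a set $G\subset E_0$, whose complement in $\R^n$ is bounded and has volume $\le C$, with the following property. Any $y,z\in G$ are joined in $E_0$ by a curve of $g$-length at most $(1+C_n\ve)|y-z|+C$ that stays within intrinsic distance $s_0$ of $G$.
\end{lemma}

\begin{proof}
For a small dimensional constant $c_n$, let $G$ consist of the points $y\in E_0$ with
\[\int_{\p T}|y-\cdot|^{1-n}\le c_n\ve^{n-1}\qquad\text{and}\qquad\int_{T'}|y-\cdot|^{1-n}\le1.\]
The isoperimetric inequality and the weak type estimate for Riesz potentials give $\Vol(\R^n\setminus G)\le C$. In particular, $G$ is $C$-dense.

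Given $y,z\in G$, choose a point uniformly at random in the ball of radius $\ve|y-z|$ about their midpoint. Its direction, seen from $y$ or from $z$, has a density $\le C_n\ve^{1-n}$ on the unit sphere. So each of the two segments to this point meets $\p T$ with probability at most $\frac14$, and its expected length inside $T'$ is at most $C$. Some choice therefore gives a polygon in $E_0$ of $g$-length at most $(1+C_n\ve)|y-z|+C$.

If $y$ and $z$ are far apart, we subdivide the segment between them into steps of length about $C'/\ve$, with $C'$ large. We move the division points into $G$ and join consecutive ones as above. The additive errors sum to at most $C_n\ve|y-z|+C$, and each piece has bounded length.
\end{proof}

\begin{proof}[Proof of \ref{margin}]
Put $\xi=(\beta-\frac18)_+$ on $\R^n$. For each cube $P$ of the unit grid let $\kappa_P=\int_P(|\nabla\xi|^2+\xi^2)$. The Sobolev inequality gives $\sum\kappa_P\le C$. Call $P$ \emph{heavy} if $\kappa_P>\kappa$, and let $J\le C/\kappa$ be the number of heavy cubes. By the local form of \eqref{sob}, the integral of $|\nabla\xi^{(2n-2)/(n-2)}|$ over all other cubes is at most $C\kappa^{1/(n-2)}$. So, for small $\kappa$, there is a regular value $s'\in(\frac12,\frac34)$ such that $B'=\{\beta\ge s'\}\subset B_0$ has boundary area at most $\eta/4$ outside the heavy cubes.

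Let $\varrho(p)$ be the distance from $u(p)$ to the heavy cubes. By \eqref{en} and the Cauchy--Schwarz inequality,
\[\int_{(B'\setminus Z_0)\cap\{\varrho<L\}}|\nabla\varrho|\le C\sqrt{JL}.\]
For large $L$ there is thus an $r\in(0,L)$ with $|\{\varrho=r\}\cap B'\setminus Z_0|\le\eta/4$. Then
\[Z_1=Z_0\cup(B'\cap\{\varrho\ge r\})\qquad\text{has}\qquad|\p Z_1|\le|\p Z_0|+\eta/2.\]
On $M\setminus Z_1$, the map $u$ is locally $(1+\ve)$-Lipschitz except where $\varrho<r$. The image of that exceptional set projects to a set of length at most $J(2L+\sqrt n)$ on any line. Therefore every curve in $M\setminus Z_1$ from $p$ to $q$ has length at least $(1+\ve)^{-1}|u(p)-u(q)|-J(2L+\sqrt n)$.

We apply \ref{paths} to $E_0=M\setminus(B_0\cup Z_0)$, which is disjoint from $Z_1$. Let $\rho$ be the intrinsic distance to $G$ in $M\setminus Z_1$. Since $\Vol(M\setminus(Z_1\cup G))\le C$, some level $s\in[s_0,s_0+C/\eta]$ of $\rho$ has area at most $\eta/4$. We set $U=\{\rho\le s\}$ and $\Phi=u$. The upper bound in \eqref{dis} holds on $G$ by \ref{paths}. It extends to $U$, because each point is joined to $G$ by a curve of length $\le s$, along which $u$ changes by a bounded amount. Finally, \eqref{vol} holds since $U\setminus G$ and $\R^n\setminus G$ have bounded volume.
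\end{proof}

\subsection{Hulls and Trapped Surfaces}\label{s2}

From now on $n=3$, and our manifolds $(N,g)$ have one end unless stated otherwise. For a conformal factor $w\to1$ we have
\[\scal(w^4g)=w^{-5}(-8\Delta w+\scal(g)\,w),\qquad H(w^4g)=w^{-3}(Hw+4\p_\nu w),\]
and the mass changes by $-\frac1{2\pi}\lim_{r\to\infty}\int_{S_r}\p_\nu w$. We recall some standard facts, see \cite{Mg} and \cite[Sec.\ 1]{HI}.

$\bullet$ \textbf{Outer Minimizing Cuts}\quad A cut $X$ is \emph{outer minimizing} if no larger cut has smaller area. Comparing it with $X\cup\{\varphi>s\}$ gives
\begin{equation}\label{out}
\int_{\p X}\varphi\le\int_{N\setminus X}|\nabla\varphi|
\end{equation}
for compactly supported $BV$-functions $\varphi\ge0$ on its exterior. Every smooth cut lies in an outer minimizing one of no larger area, with $C^{1,1}$-boundary.

$\bullet$ \textbf{Hulls}\quad A \emph{$\Lambda$-hull} is an outer minimizing $C^{1,1}$-cut $B$ that contains a neighborhood of $\p N$, has $|\p B|\le\Lambda$, and whose exterior embeds into $\R^3$, properly at infinity, with lengths of vectors distorted by at most the factor $\Lambda$. From \eqref{out} and the Euclidean isoperimetric inequality we get, for bounded $Y\subset N\setminus B$ and functions $\zeta$ vanishing at infinity,
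\begin{equation}\label{iso}
\Vol(Y)^{2/3}\le C\,|\p Y\setminus B|,\qquad\|\zeta\|_{L^6(N\setminus B)}+\|\zeta\|_{L^4(\p B)}\le C\,\|\nabla\zeta\|_{L^2(N\setminus B)}.
\end{equation}
For the second inequality one applies the $L^1$-estimates to $\zeta^4$.

$\bullet$ \textbf{Bubbles}\quad Let $h\ge0$ be smooth with compact support, and let $H\le h$ on $\p N$. Then $|\p X|+\int_{N\setminus X}h$ has a minimizer among all cuts. It has a smooth boundary with $H=h$ and a connected exterior, and it is outer minimizing. If $h$ is supported in a hull $B$, intersecting with $B$ does not increase the functional, so we may take $X\subset B$.

\begin{lemma}[\textbf{Cheap Levels}]\label{ode}
Let $\rho$ be locally $1$-Lipschitz on a set $Y$ of volume $\le C$, and put $a(r)=|Y\cap\{\rho=r\}|$. If $\Vol(Y\cap\{\rho>r\})^{2/3}\le C(a(r)+b)$ for almost all $r\ge r_0$, then the set of $r\ge r_0$ with $a(r)>b$ has measure at most $C$.
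\end{lemma}

\begin{proof}
The function $\Vol(Y\cap\{\rho>r\})^{1/3}$ is non-increasing and bounded. By the coarea formula, its derivative is at most $-c$ at almost every such $r$.
\end{proof}

\begin{lemma}[\textbf{Trapping}]\label{trap}
Let $(N,g)$ have a $\Lambda$-hull $B$, and let $h>0$ be a constant, sufficiently small in terms of $\Lambda$. Assume $H\le h$ on $\p N$ and $\scal(g)\ge-\sigma$, where $\sigma\ge0$ is smooth, supported in $B$, and
\[\int\sigma\varphi\le\frac h2\int|\nabla\varphi|\qquad\text{for all compactly supported }\varphi\ge0.\]
Then there are a smooth outer minimizing cut $X\subset B$ and a function $w\ge1$ on its exterior, such that $w^4g$ has $\scal\ge0$ and a boundary with $H\le0$. With $b=\int\sigma+2h|\p X|$, the mass increases by at most $b$, and $\int|\nabla w|^2\le2b$.
\end{lemma}

\begin{proof}
Let $\chi\in[0,1]$ be smooth, supported in $B$, and equal to $1$ on $B$ outside a thin inner collar of $\p B$, of width $\delta$. Let $X\subset B$ be a bubble for $h\chi$. For $\varphi\ge0$ put
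\[L=\int_{B\setminus X}|\nabla\varphi|+\int_{\p B}\varphi,\qquad\ell(\varphi)=\int_{N\setminus X}\sigma\varphi+2h\int_{\p X}\varphi.\]
Comparing $X$ with $X\cup(B\cap\{\varphi>s\})$ gives $\int_{\p X}\varphi+h\int_{B\setminus X}\chi\varphi\le L$. Hence $\varphi\,1_{B\setminus X}$ has total variation at most $2L$. It follows that its integral against $\sigma$ is at most $hL$, and that its integral over the collar is at most $4\delta L$. For small $\delta$ we obtain
\[\ell(\varphi)\le3.1\,hL-2h^2\int_{B\setminus X}\varphi.\]
We take $\varphi=\zeta^2$, use $6.2\,h|\zeta||\nabla\zeta|-2h^2\zeta^2\le5|\nabla\zeta|^2$, and bound the integral over $\p B$ by \eqref{iso}. For small $h$ this gives
\[\ell(\zeta^2)\le6\int_{N\setminus X}|\nabla\zeta|^2.\]
So $8\int|\nabla z|^2-\ell(z^2)-2\ell(z)$ has a minimizer $z\ge0$ vanishing at infinity. Then $w=1+z$ solves $-8\Delta w=\sigma w$, with $4\p_\nu w=-hw$ on $\p X$. This gives both curvature conditions. Testing the equation with $z$ yields
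\[2\|\nabla z\|_2^2\le\ell(z)\le\sqrt{6b}\,\|\nabla z\|_2.\]
Thus $\|\nabla z\|_2^2\le\frac32b$ and $\ell(z)\le3b$. The mass increases by $\ell(w)/16\pi\le b$.
\end{proof}

\begin{lemma}[\textbf{Penrose Inequality with Error}]\label{pen}
Let $(N,g)$ have $\scal\ge0$, mass $m$, a $\Lambda$-hull, and an outer minimizing boundary $\Sigma$ of area $A$. Assume $H\le\lambda+1_{\Sigma_1}$, where $\lambda\ge0$ and $\Sigma_1\subset\Sigma$ is compact with $|\Sigma_1|\le a$. If $\lambda$ and $a>0$ are small in terms of $\Lambda$, then
\[\sqrt{A/16\pi}\le m+C(\lambda+a^{2/3}).\]
\end{lemma}

\begin{proof}
Choose a smooth $q\ge0$ on $\Sigma$ with $q\ge a^{-1/3}$ on $\Sigma_1$ and $\int q\le2a^{2/3}$. Let $v\ge0$ be harmonic, vanishing at infinity, with $\p_\nu v=-q$. For $w=1+v$, the metric $w^4g$ has mass at most $m+a^{2/3}$, and its boundary satisfies
\[H(w^4g)=w^{-2}(H-4q/w)\le\lambda+a^{2/3}.\]
To check this on $\Sigma_1$, distinguish the cases $w\le4a^{-1/3}$ and $w>4a^{-1/3}$.

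We have $\int|\nabla\min\{v,1\}|^2\le\int q\le2$. By \eqref{iso} and the coarea formula, some level $\{v=s\}$, $s\in(\frac12,1)$, has area at most $C$ outside the given hull. So $w^4g$ has a $C$-hull. We apply \ref{trap} with $\sigma=0$ and $h=\lambda+a^{2/3}$, and then (P). Both conformal factors are $\ge1$, so every cut still has area at least $A$.
\end{proof}

\subsection{Doubling and Concentration}\label{s3}

In this section $(N,g)$ has $\scal\ge0$, mass $m\in[1,\Lambda]$, and a $\Lambda$-hull. Its boundary $\Sigma$ is outer minimizing, of area $A$, and
\[A\ge0.99\cdot16\pi m^2,\qquad H\le h_*,\]
where $h_*$ is small in terms of $\ve$ and $\Lambda$. We put $\mu=\int_\Sigma\max\{H,0\}$.

Let $\mathcal T$ be the set of smooth harmonic functions $0\le\phi\le1$ that vanish at infinity and have $\p_\nu\phi\le0$ on $\Sigma$. We define
\[\fl(\phi)=-\frac1{4\pi}\int_\Sigma\p_\nu\phi,\qquad\bar\phi=\frac1A\int_\Sigma\phi,\qquad e=\sup_{\phi\in\mathcal T}\big(m\bar\phi-\fl(\phi)\big)\ge0.\]
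We call $e$ the \emph{gain}. It measures how fast the deformations $(1+\tau\phi)^4g$ can decrease $m/\sqrt A$. Let $f\in\mathcal T$ be the function with $f=1$ on $\Sigma$, and put
\[\capa=\fl(f),\qquad\psi=1-f/2.\]
Then $m-\capa\le e$.

\begin{lemma}[\textbf{Doubling}]\label{double}
We have $\capa\le m+C\mu$. For every $t>e+\mu$ there is a chart $(\beta,x)$ on the double of $N$, of Euclidean energy $\le Ct$, which on $N$ has the distortion of an $\ve$-chart for the metric $\psi^4g$.
\end{lemma}

\begin{proof}
Let $N'$ be the mirror copy of $N$. For small $\kappa>0$, the function
\[\hat\psi=1-(1-\kappa)f/2\ \text{ on }N,\qquad\hat\psi=\kappa+(1-\kappa)f/2\ \text{ on }N'\]
is $C^1$ across $\Sigma$. The metric $\hat\psi^4g$ has $\scal\ge0$ on both halves and mass $m-(1-\kappa)\capa$. Along $\Sigma$ the mean curvature jumps by $2H\hat\psi^{-2}$.

Miao's mollification \cite[Sec.\ 3]{Mi} gives smooth metrics $g_\delta$, converging uniformly and unchanged outside a $\delta$-neighborhood of $\Sigma$, with $\scal(g_\delta)\ge-\sigma$. Here $\sigma$ is supported in that neighborhood. It is at most a bounded function, uniformly in $\delta$, plus $C\max\{H,0\}$ times an approximate identity in the normal variable. We write $o(1)$ for terms that vanish when first $\delta\to0$ and then $\kappa\to0$. By \eqref{out} on $N$, and integration along the normal lines,
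\[\int\sigma\le C\mu+o(1),\qquad\int\sigma\varphi\le(Ch_*+o(1))\int|\nabla\varphi|.\]
We truncate $N'$ along a large sphere, which has $H<0$. The union of $N'$ and the given hull lies in a $C$-hull for $g_\delta$. So \ref{trap} applies, for a small $h$ fixed below, once $h_*$ is much smaller than $h$. We obtain a cut $X$ and a metric $w^4g_\delta$ whose mass satisfies
\[0<\tilde m\le m-\capa+b+o(1)\le C,\qquad b\le C\mu+2h|\p X|+o(1).\]
By \ref{charts}(ii), this metric has an $\ve/4$-chart of energy $\le C\tilde m$. Its bad set encloses $X$. Since $X$ is outer minimizing and $w\ge1$, we get $|\p X|\le C\tilde m^2\le C\tilde m$, with $C$ independent of $h$. We fix $h$ so that $2h|\p X|\le\tilde m/2$. Then
\[0\le\tilde m\le2(m-\capa)+C\mu+o(1).\]
This proves the first claim, and also $\tilde m+b\le Ct$. Finally we multiply $1-\beta$ by a cut-off function of $w$ that vanishes for $w\ge1+\ve/10$. This costs energy at most $Cb$ and gives the asserted distortion.
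\end{proof}

\begin{lemma}[\textbf{Concentration in One Ball}]\label{one}
If $t$ is small in terms of $\ve$ and $\Lambda$, there is a Euclidean ball $Q$ of radius $\le C$ such that $\Sigma\setminus x^{-1}(Q)$ has area at most $Ct^2$.
\end{lemma}

\begin{proof}
We work in the chart and extend $f$ by $1$ to the mirror side. The Sobolev inequality for $\max\{f,\beta\}$ and for $\beta$, and \eqref{out} for $\beta^4$, give
\begin{equation}\label{small}
\Vol\{f>\ve\}\le C,\qquad\Vol\{\beta>\ve\}\le Ct^3,\qquad|\Sigma\cap\{\beta>\ve\}|\le Ct^2,
\end{equation}
where the volumes are Euclidean. Let $\xi\ge0$ be Lipschitz, compactly supported, and zero on $\{\beta=1\}$. As in \eqref{iso},
\begin{equation}\label{tr}
\|\xi\|_{L^6(N)}+\|\xi\|_{L^4(\Sigma)}\le C\|\nabla\xi\|_{L^2(N)}.
\end{equation}
We claim that, in the metric $g$,
\begin{equation}\label{gain}
\int_N\big(2\nabla f\cdot\nabla\xi-|\nabla\xi|^2\big)\le4\pi\frac mA\,|\Sigma\cap\{\xi>0\}|+Ct.
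\end{equation}
Put $\zeta=f-\xi$ and $S=\Sigma\cap\{\xi=0\}$. For small $\vartheta>0$, let $\chi\ge0$ be smooth on $\Sigma$, positive on $S$, and supported in $\{\zeta>1-\vartheta\}$. The minimizer $\phi_j$ of $\int_N|\nabla\phi|^2+j\int_\Sigma\chi(1-\phi)^2$ belongs to $\mathcal T$, and the minimum equals $4\pi\fl(\phi_j)$. It is at most $(1-\vartheta)^{-2}\int|\nabla\zeta|^2$. In particular $\phi_j\to1$ in $L^2(S)$ as $j\to\infty$. The definition of $e$ now gives
\[\frac1{4\pi}\int|\nabla\zeta|^2\ge\frac mA|S|-e.\]
We subtract this from $\frac1{4\pi}\int|\nabla f|^2=\capa\le m+C\mu$ and get \eqref{gain}.

\textbf{1. A Cube with Definite Area.} For each unit cube $P$, take a cut-off function $\eta_P$ equal to $1$ on $P$ and supported in the doubled cube. Put $\xi_P=\eta_P(1-\beta)(f-\frac12)_+$. Then $\sum\|\nabla\xi_P\|_2^2\le C$, by \eqref{small}. By \eqref{tr}, the areas $A_P=|\Sigma\cap P\cap\{\beta\le\frac12\}|$ satisfy $\sum A_P^{1/2}\le C$. Since $\sum A_P\ge A-Ct^2$, some $A_P$ is at least $c$. We center the chart at this cube.

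\textbf{2. Little Area Far Away.} Given a small $\eta>0$, there is an $r\in[2,C/\eta]$ such that both $\Vol\{f>\ve\}$ and the area of $\Sigma$ are at most $\eta$ inside the shell $r\le|x|\le r+1$. We write $\omega$ for terms bounded by $C\sqrt{\eta+t}$. Let $\eta_0$ be the inner or the outer cut-off function across this shell, and put
\[\theta=\eta_0(1-\beta),\qquad\xi=\theta\,(f-\ve)_+,\qquad A'=|\Sigma\cap\{\xi>0\}|.\]
The term $(f-\ve)_+\nabla\theta$ has $L^2$-norm at most $\omega$ on $\R^3$. Therefore $\int_N\nabla f\cdot\nabla\xi\ge\int_N|\nabla\xi|^2-\omega$, and \eqref{gain} gives
\begin{equation}\label{up}
\int_N|\nabla\xi|^2\le4\pi\frac mA\,A'+\omega.
\end{equation}
We play this against an inequality between capacity and area, of the kind studied in \cite{PS} and \cite{X}. Put $z=-2\log(1-\xi/2)$. Since $1-\xi/2\ge\psi$, the Euclidean energy $\mathcal E$ of $z$ on $\R^3$ satisfies
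\[\mathcal E\le(1+\ve)^5\int_N|\nabla\xi|^2+\omega.\]
On a part of $\Sigma$ of area $A'-\omega$ we have $z\ge z_1:=-2\log(1-(1-\ve)^2/2)$. By \eqref{out} and $\psi\ge\frac12$, almost every level of $z$ in $(0,z_1)$ has Euclidean area at least
\[a_0=\frac{A'-\omega}{16(1+\ve)^2}.\]
Put $z_0=\frac34z_1$, and split $\mathcal E=\mathcal E_1+\mathcal E_2$ into the parts from $\{z<z_0\}$ and $\{z\ge z_0\}$. The isocapacitary inequality \cite{PS} and the coarea formula give
\[\Vol\{z\ge z_0\}\le\frac{4\pi}3\Big(\frac{\mathcal E_1}{4\pi z_0^2}\Big)^3,\qquad(z_1-z_0)\,a_0\le\big(\mathcal E_2\Vol\{z\ge z_0\}\big)^{1/2}.\]
Since $\mathcal E_1^3\mathcal E_2\le\frac{27}{256}\mathcal E^4$, we obtain $a_0\le\frac{16}9\,\mathcal E^2/(4\pi z_1^4)$. For $\ve\le10^{-4}$ we have $z_1^4>3.688$. Together with \eqref{up} this yields
\[A'\le(1+\ve)^{12}\,\frac{64}{9z_1^4}\cdot\frac{16\pi m^2}A\cdot\frac{A'^2}A+\omega\le1.96\,\frac{A'^2}A+\omega.\]
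Hence $A'\le\omega$ or $A'\ge0.505\,A$. For small $\eta$ and $t$, step 1 shows that the second alternative holds for the inner cut-off. The inner and outer areas sum to at most $A+\eta$, so the first alternative holds for the outer cut-off. By \eqref{up}, the outer function, which we call $\xi_0$, has $\int_N|\nabla\xi_0|^2\le\omega$.

\textbf{3. De Giorgi Iteration.} Put $r_j=r+2-2^{-j}$ and $k_j=\frac12-2^{-j-2}$. For $j\ge1$, let $\eta_j$ vanish for $|x|\le r_{j-1}$ and equal $1$ for $|x|\ge r_j$, with $|\nabla\eta_j|\le C2^j$. Set
\[\theta_j=\eta_j(1-\beta),\qquad\xi_j=\theta_j(f-k_j)_+,\qquad Y_j=t+\int_N|\nabla\xi_j|^2,\]
where the last definition also applies for $j=0$. On $\{\xi_j>0,\ \beta\le\frac12\}$ we have $\xi_{j-1}\ge2^{-j-3}$, and on the part of this set in $\Sigma$ even $\xi_{j-1}\ge\frac14$. By \eqref{small} and \eqref{tr},
\begin{equation}\label{dg}
\Vol(N\cap\{\xi_j>0\})\le C^jY_{j-1}^3,\qquad|\Sigma\cap\{\xi_j>0\}|\le CY_{j-1}^2.
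\end{equation}
We insert $\theta_j\xi_j$ into \eqref{gain}. On $\{\xi_j>0\}$ the integrand is at least $\frac12\theta_j^2|\nabla f|^2-12|\nabla\theta_j|^2$. So there is a constant $K\ge1$, depending only on $\ve$ and $\Lambda$, with
\[Y_j\le Kt+K^jY_{j-1}^2\qquad\text{as long as }Y_{j-1}\le1.\]
Put $\gamma=1/(2K)$. We fix $\eta$, and take $t$ so small that $Y_0\le\gamma^2$ and $t\le\gamma^3$. By induction, $Y_j\le\gamma^{j+2}$ as long as $t\le\gamma^{j+3}$. For the last such $j$ we have $Y_j\le Ct$. Now \eqref{dg} for $j+1$ and \eqref{small} prove the lemma, with $Q=\{|x|\le r+2\}$.
\end{proof}

\begin{proposition}[\textbf{Exteriors of Small Gain}]\label{pic}
Let $t>e+\mu$ be small in terms of $\ve$ and $\Lambda$. Then there are a closed connected domain $E\subset N$ with bounded complement, an embedding $x:E\to\R^3$, and a set $E_Q\subset E$, the preimage of a ball $Q$ of radius $\le C$, such that
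\begin{equation}\label{cost}
|\p E\setminus\Sigma|+|\Sigma\setminus E_Q|\le Ct^2.
\end{equation}
For every metric $g'$ with $\psi^4g\le g'\le g$, we have $\frac15|v|\le|dx(v)|\le(1+\ve)|v|$, and $(E,g',x)$ satisfies \eqref{dis} and \eqref{vol} with the constants $(C_3\ve,C)$.
\end{proposition}

\begin{proof}
Let $E_0$ be the part of $N$ outside the bad set of the chart in \ref{double}. Then $|\p E_0\setminus\Sigma|\le Ct^2$. We apply \ref{paths} to $(E_0,g)$, with $T'=\{f>\ve\}$. Let $\rho$ be the intrinsic distance to $G$ in $E_0$, and let $a(s)=|\{\rho=s\}|$.

By \eqref{out}, the part of $\Sigma$ adjacent to $\{\rho>s\}$ has area at most $a(s)+Ct^2$. The Euclidean isoperimetric inequality therefore gives $\Vol\{\rho>s\}^{2/3}\le C(a(s)+t^2)$. By \ref{ode}, there is an $s\in[s_0,s_0+C]$ with $a(s)\le t^2$. We let $E$ be the closure of $\{\rho\le s\}$. Then \eqref{cost} follows from \eqref{out}, applied to $N\setminus E$, and from \ref{one}. The remaining claims follow from \ref{paths} and \eqref{small}.
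\end{proof}

\subsection{Conformal Inflation}\label{s4}

Now $M$ is the exterior region of \ref{extremal}. We fix $C$-hulls $B$ and $B^+$ with $B_0\subset B\subset\operatorname{int}B^+$. Integrals without a named metric refer to $g$. The symbol $o(1)$ denotes terms that tend to $0$ with the step size $\tau$, for fixed $M$.

\begin{proposition}[\textbf{Inflation}]\label{flow}
Let $h\ge0$ be smooth and supported in $B^+$. Let $\Omega_0$ be a smooth cut with $H=h$ that minimizes
\[\mathcal F(Z)=|\p Z|+\int_{M\setminus Z}h\]
among the cuts containing it. For small $\tau>0$ and $0\le k\le K=\lfloor1/(2\tau)\rfloor$, there are increasing smooth cuts $\Omega_k$ and metrics $g_k=w_k^4g$ on their exteriors $N_k$, with the following properties. We write $m_k$, $A_k$, $e_k$ for the mass, the boundary area and the gain of $(N_k,g_k)$, and $I_k=\tau\sum_{j<k}e_j$.

\emph{(i)} The function $w_k$ is $g$-harmonic, with $1\le w_k\le(1+\tau)^k\le2$. Also $1\le m_k\le C$, and $(N_k,g_k)$ has a $C$-hull.

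\emph{(ii)} The cut $\Omega_k$ minimizes $\mathcal F_k(Z)=|\p Z|_{g_k}+(1+\tau)^{4k}\int_{M\setminus Z}h$ among the cuts containing it. Its boundary $\Sigma_k$ has $H(g_k)\le Ch$, and $\mathcal F_k(\Omega_k)\le(1+\tau)^{4k}\mathcal F(\Omega_0)\le C$.

\emph{(iii)} There are numbers $\Gamma_k\in[1,(1+\tau)^{2k}]$ with
\begin{equation}\label{mono}
\frac{m_k}{\Gamma_k}\le1-cI_k,\qquad\frac{A_k}{\Gamma_k^2}\ge|\p\Omega_0|+\int_{\Omega_k\setminus\Omega_0}h-o(1).
\end{equation}
\end{proposition}

\begin{proof}
We start with $w_0=1$ and $\Gamma_0=1$. Comparison with $\Omega_0\cup B^+$ and the bound $|\p\Omega_0\setminus B^+|\le C$ give $\mathcal F(\Omega_0)\le C$. Here we may and do assume $\Omega_0\subset B^+$, which is the only case we use.

Given stage $k$, choose $\phi\in\mathcal T$ for $(N_k,g_k)$ with $m_k\bar\phi-\fl(\phi)\ge e_k/2$. Put
\[w_{k+1}=w_k(1+\tau\phi),\qquad\Gamma_{k+1}=\Gamma_k(1+2\tau\bar\phi).\]
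Then $w_{k+1}$ is $g$-harmonic. Inductively, $\Sigma_k$ has $H(g_k)=(1+\tau)^{4k}hw_k^{-6}$. Since $\phi\le1$ and $\p_\nu\phi\le0$, it has $H(g_{k+1})\le(1+\tau)^{4k+4}hw_{k+1}^{-6}$. So it is a barrier for $\mathcal F_{k+1}$, and we let $\Omega_{k+1}\supset\Omega_k$ be a bubble for this functional in $N_k$. Comparing it with $\Omega_k$ proves (ii). A $C$-hull is obtained by enlarging $B\cup\Omega_k$. For the mass we have
\[m_k\le m_{k+1}=m_k+2\tau\fl(\phi)\le m_k(1+2\tau\bar\phi)-\tau e_k.\]
This proves (i) and the first inequality in \eqref{mono}.

Put $W_k=\Omega_{k+1}\setminus\Omega_k$. By (ii), and by \eqref{out} for $\phi\,1_{W_k}$,
\[|\Sigma_{k+1}|_{g_k}\ge A_k+(1+\tau)^{4k}\int_{W_k}h,\qquad\int_{\Sigma_{k+1}}\phi\,dA_{g_k}\ge A_k\bar\phi-\int_{W_k}|\nabla\phi|\,dV_{g_k}.\]
The energy of $\phi$ is at most $4\pi\fl(\phi)\le C$, so the last integral is at most $C\Vol(W_k)^{1/2}$. Using $(1+\tau\phi)^4\ge1+4\tau\phi$ we obtain
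\[\frac{A_{k+1}}{\Gamma_{k+1}^2}\ge\frac{A_k}{\Gamma_k^2}+(1-4\tau)\int_{W_k}h-C\tau^2-C\tau\Vol(W_k)^{1/2}.\]
By \eqref{iso}, $\sum\Vol(W_k)\le\Vol(B)+C$. Hence $\tau\sum\Vol(W_k)^{1/2}=O(\sqrt\tau)$, and summation gives the second inequality in \eqref{mono}.
\end{proof}

\subsection{Horizons and Tunnels}\label{s5}

We now prove \ref{extremal}. We first choose $h_0$ small and then $V$ large. The constants $C,c$ depend on neither of them. Fix a smooth $\chi\in[0,1]$ that equals $1$ on $B$ and is supported in $B^+$, and put $\mathcal V(Z)=\int_{M\setminus Z}\chi$.

\textbf{Quiet Stages}\quad Consider an inflation with $h\le2h_0$ and $\mathcal V(\Omega_0)\le V$. By \eqref{hyp} and \eqref{mono},
\[A_k/\Gamma_k^2\ge(1-h_0)16\pi-o(1).\]
Thus every stage satisfies the assumptions of Ch.\ \ref{s3}, with $\Lambda=C$ and $\mu_k\le Ch_0$. Lemma \ref{pen} with $\Sigma_1=\emptyset$ gives $\sqrt{A_k/16\pi}\le m_k+Ch_0$. Therefore
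\begin{equation}\label{tot}
I_K\le Ch_0.
\end{equation}
We call a stage \emph{quiet} if $e_k\le\sqrt{h_0}$. By \eqref{tot}, such stages exist. At a quiet stage we apply \ref{pic} with
\[t=e_k+\mu_k+\tau\le2\sqrt{h_0}.\]
The function $\psi w_k$ is $g$-harmonic, at most $1$ on $\Sigma_k$, and tends to $1$ at infinity. So $\psi^4g_k\le g\le g_k$, and the conclusions of \ref{pic} hold for the original metric $g$.

\textbf{Locating the Horizon}\quad We first run the inflation for $h=h_0\chi$, starting from a bubble. Then $\mathcal V(\Omega_0)\le C/h_0\le V$. A quiet stage gives sets $E'$ and $E'_Q$. We fix $p_0\in E'_Q$ and put $d=\dist_g(p_0,\cdot)$.

\begin{lemma}[\textbf{Common Location}]\label{loc}
There is a constant $D_0$, depending only on $\ve$, such that $E_Q\subset\{d\le D_0\}$ at every quiet stage of every inflation as above.
\end{lemma}

\begin{proof}
The sets $E_Q$ and $E'_Q$ have diameter at most $C$. So, if the claim fails, then $E_Q\subset\{d>D_0-C\}$, while $E'_Q\subset\{d\le C\}$. For $r\in(C,D_0-C)$ consider the cut
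\[Y=(\{d>r\}\setminus E')\cup(\{d\le r\}\setminus E).\]
By \eqref{cost}, its boundary consists of parts of $\p E$ and $\p E'$ of area at most $Ch_0$, and of the part of $\{d=r\}$ in the symmetric difference of $E$ and $E'$. The sets $E\setminus E'$, $E'\setminus E$, $B\cap E$ and $B\cap E'$ are bounded, have perimeter $\le C$, and embed into $\R^3$ with bounded distortion. Hence they have volume $\le C$. For large $D_0$, the coarea formula gives an $r$ with $|\p Y|\le1$. Since $\Vol(B\setminus Y)\le C\le V$, this contradicts \eqref{hyp}.
\end{proof}

\textbf{Penalties for Depth and Volume}\quad Let $\chi_1$ be smooth, with $0\le\chi_1\le\chi$, vanishing on $\{d\le D_0+1\}$ and equal to $\chi$ on $\{d\ge D_0+2\}$. For $\lambda'\ge0$ we minimize
\[|\p Z|+\int_{M\setminus Z}(h_0\chi_1+\lambda'\chi)\qquad\text{among the cuts $Z\subset B^+$ with }\mathcal V(Z)\le V.\]
Since $B^+$ is outer minimizing, the restriction $Z\subset B^+$ does not change the minimum. Let $\lambda$ be the infimum of those $\lambda'$ for which some minimizer has $\mathcal V\le V/2$. Comparison with $B^+$ shows $\lambda\le C/V\le h_0$. We put $h=h_0\chi_1+\lambda\chi$.

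By compactness there is a minimizer $\Omega_0$ for $\lambda$ with $\mathcal V(\Omega_0)\le V/2$. The constraint is inactive for it. So it is smooth, with $H=h$, and \ref{flow} applies.

If $\lambda=0$, we put $Z_0=\Omega_0$. If $\lambda>0$, compactness also gives a minimizer $Z'$ with $\mathcal V(Z')\ge V/2$, and we put $Z_0=Z'\cap\Omega_0$. By submodularity of the perimeter,
\[\mathcal F(Z_0)\le\mathcal F(Z')+\mathcal F(\Omega_0)-\mathcal F(Z'\cup\Omega_0)\le\mathcal F(\Omega_0).\]
In both cases $\mathcal V(Z_0)\le2V$ and $\lambda\mathcal V(Z_0)\ge\lambda V/2$. We run the inflation from $\Omega_0$. Then \eqref{mono} gives
\begin{equation}\label{acc}
|\p Z_0|+\int_{\Omega_k\setminus Z_0}h\le\frac{A_k}{\Gamma_k^2}+o(1).
\end{equation}

\textbf{Superlinear Errors}\quad Let $k$ be a quiet stage. By \ref{loc} and \eqref{cost},
\begin{equation}\label{far}
|\Sigma_k\cap\{d>D_0\}|\le Ct^2.
\end{equation}
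Hence $\mu_k\le C\lambda+Ct^2$. Since $t$ is small, it follows that $t\le C(e_k+\lambda+\tau)$. We apply \ref{pen} with $\Sigma_1=\Sigma_k\cap\supp\chi_1$ and $a=Ct^2$, and we use \eqref{mono}. This gives
\begin{equation}\label{bud}
\frac{A_k}{\Gamma_k^2}\le16\pi-cI_k+C(\lambda+e_k^{4/3})+o(1).
\end{equation}
Comparing $\Omega_k$ with $M\setminus E$ in \ref{flow}(ii) shows $\lambda\int_{N_k\setminus E}\chi\le Ct^2$. Also $\Vol(B^+\cap E)\le C$. Therefore
\begin{equation}\label{lam}
\lambda\int_{\Omega_k\setminus Z_0}\chi=\lambda\mathcal V(Z_0)-\lambda\mathcal V(\Omega_k)\ge\lambda V/2-C\lambda-Ct^2.
\end{equation}

\textbf{Assembling the Region}\quad We choose $r\in[D_0+2,\,D_0+C+2/h_0]$ such that
\[|\{d=r\}\cap B\cap\Omega_k\setminus Z_0|\le h_0\int_{\Omega_k\setminus Z_0}\chi_1,\qquad|\{d=r\}\cap\Omega_k\setminus B|\le t^2.\]
The first condition fails on a set of $r\ge D_0+2$ of measure at most $1/h_0$, by the coarea formula. The second fails on a set of measure at most $C$, by \ref{ode} for $Y=\Omega_k\setminus B$, whose hypothesis follows from \eqref{iso} and \eqref{far}.

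From $(\Omega_k\cap\{d\le r\})\setminus Z_0$ we remove a thin wall, namely a collar inside $\Omega_k$ over a small neighborhood of $\Sigma_k\setminus E_Q$ in $\Sigma_k$. We call the rest $U_{\rm in}$. It meets $E$ only along $E_Q$, and $\Vol(U_{\rm in})\le2V+C$. By \eqref{cost},
\[|\p(E\cup U_{\rm in})|\le|\p Z_0|+h_0\int_{\Omega_k\setminus Z_0}\chi_1+Ct^2.\]
The set $U_{\rm in}$ may be disconnected, or long in its intrinsic metric. But each of its points is within distance $r+D_0$ of $E_Q$ in $M$. After smoothing, we choose a finite intrinsic $1$-net in $U_{\rm in}$. We join its points to $E_Q$ by disjoint arcs in $M$ of length at most $r+D_0+1$, transverse to the boundary. Along each arc we add a thin tube. Except at its two ends, we isolate this tube from the rest by removing a thin sleeve around it. As the radii tend to zero, the changes in area and volume tend to zero, and so does the increase of the existing intrinsic distances. We call the resulting region $U$.

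Let $\Phi=x$ on what remains of $E$, and let $\Phi$ map $U_{\rm in}$ and the tubes to the center of $Q$. A curve in $U$ can enter or leave $E$ only in $E_Q$. This gives the lower bound in \eqref{dis}. The upper bound and \eqref{vol} follow from \ref{pic}, the lengths of the tubes, and the volume bound for $U_{\rm in}$. So $U$ is $(C_3\ve,D)$-Euclidean, with $D=D(\ve)$. By \eqref{acc} and \eqref{lam},
\begin{equation}\label{fin}
|\p U|\le\frac{A_k}{\Gamma_k^2}-\lambda V/2+C(\lambda+e_k^2)+o(1).
\end{equation}
We fix $V$ so large that \eqref{bud} and \eqref{fin} give, with constants $c_1,C_1$ depending only on $\ve$,
\[|\p U|\le16\pi-2c_1I_k-\lambda+C_1e_k^{4/3}+o(1).\]

\textbf{Choice of the Stage}\quad Put $J_j=c_1I_j+\tau$, and let $k$ be the first index with $C_1e_k^{4/3}\le J_k$. Before this index we have $J_{j+1}\ge J_j+c\tau J_j^{3/4}$. Since $J_j\ge\tau$, this implies $J_{j+1}^{1/4}\ge J_j^{1/4}+c\tau$. Thus
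\begin{equation}\label{time}
J_j\ge(c\,j\tau)^4\qquad\text{for }j\le k.
\end{equation}
By \eqref{tot}, for small $h_0$ the index $k$ occurs before $K$. It is quiet, since $e_k\le Ch_0^{3/4}$. For this stage,
\[|\p U|\le16\pi-c_1I_k-\lambda+o(1).\]
Hence $|\p U|<16\pi$ for a suitable $\tau$, unless $\lambda=0$ and $I_k\to0$ as $\tau\to0$.

\subsection{Vanishing Gain Case}\label{s6}

Finally, assume $\lambda=0$ and $I_k\to0$, where $k$ is the stage just chosen. Then $e_k\to0$ and $t\to0$. By \eqref{time} we also have $k\tau\to0$. So $\Gamma_k\to1$, and $w_k\to1$ uniformly. If $\liminf A_k<16\pi$, then \eqref{fin} gives $|\p U|<16\pi$ for a suitable $\tau$. We may therefore assume $\liminf A_k\ge16\pi$.

A subsequence of the $\Omega_k$ converges locally in $L^1$ to a set $\Omega_*\supset\Omega_0$. By \ref{flow}(ii) and lower semicontinuity, $\Omega_*$ again minimizes $\mathcal F$ under the volume constraint, which is inactive, and $|\p\Omega_*|=\lim A_k\ge16\pi$. In particular, $\p\Omega_*$ is compact and smooth, with $H=h$.

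By \eqref{far}, the area of $\Sigma_k$ in the open set $\{h>0\}$ tends to zero. So $\p\Omega_*$ does not meet this set, and it is a minimal surface. Since $M$ is an exterior region, $\p\Omega_*\subset\p M$. Thus $|\p M|\ge16\pi$, and $\p M$ is outer minimizing. By (P), $M$ is the exterior Schwarzschild space. This completes the proof of \ref{extremal}, and with it the proof of Theorem 2. \qed

\end{document}
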